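\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\newcommand{\ep}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Integer eigenvalues, uniformly in dimension and height]{The number of integer matrices having a prescribed integer eigenvalue, uniformly in the dimension and the height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fill an $n\times n$ matrix with random integers between $-k$ and $k$. How likely is it to be singular, to have a given integer $\lambda$ as an eigenvalue, or to have some integer eigenvalue? Asymptotic answers have required one of $n$ and $k$ to be held fixed. We prove a single formula that is valid for all $n$, $k$ and $\lambda$. In particular, the singularity probability is $(2k+1)^{-n}(2n^2+v_n\log k+O(e^{-cn}))$, where $c>0$ and the implied constant are absolute and $v_n=n^{-n/2}e^{O(n)}$ is explicit.
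\end{abstract}

\maketitle

\section{Introduction}

A random integer matrix has two parameters, its dimension $n$ and the size $k$ of its entries, and each has its own literature on singularity and integer eigenvalues. Number theorists fix $n$ and let $k$ grow; they find that null vectors of all sizes contribute, which produces a factor $\log k$. Combinatorialists fix $k$ and let $n$ grow; they find that only the very shortest null vectors matter. In this paper we determine the probability when $n$ and $k$ are both arbitrary.

Following Martin and Wong \cite{MW}, who treated $n=2$, let $\M_n(k)$ be the set of $n\times n$ integer matrices with entries in $[-k,k]$. Let $\M_n^\lambda(k)$ consist of those with eigenvalue $\lambda$, and let $\M_n^\Z(k)$ be the union of the $\M_n^\lambda(k)$ over $\lambda\in\Z$. We always write
\[
q=2k+1,
\]
so that $|\M_n(k)|=q^{n^2}$. For nonzero $y\in\R^n$, of Euclidean length $|y|$, put
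\[
g_y(t)=|y|^{-1}\vol_{n-1}\big\{x\in[-\tfrac12,\tfrac12]^n: x\cdot y=t\big\},
\qquad G(y,\delta)=\prod_{i=1}^n g_y(\delta y_i).
\]

\begin{theorem}\label{main}
Define
\[
E_n(\delta)=2n\,\mathbf 1\{|\delta|<\tfrac12\}+2n(n-1)\max\{0,1-|\delta|\}^2,
\qquad
V_n(\delta)=\frac{n-1}{2\zeta(n)}\int_{S^{n-1}}G(\omega,\delta)\,d\omega,
\]
where $d\omega$ is surface area. Then for all integers $n\ge2$, $k\ge1$ and $\lambda$,
\begin{equation}\label{formula}
|\M_n^\lambda(k)|=q^{n^2-n}\big(E_n(\lambda/q)+V_n(\lambda/q)\log k+O(e^{-cn})\big),
\end{equation}
where $c>0$ and the implied constant are absolute.
\end{theorem}

The term $E_n$ counts left and right eigenvectors of the form $e_i$ or $e_i\pm e_j$. The term $V_n\log k$ counts long eigenvectors. Every hyperplane section of the unit cube has volume at most $\sqrt2$ (Ball \cite{Ball}), and every central section has volume at least $1$ (Hensley \cite{Hen}). Hence
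\begin{equation}\label{size}
G(y,\delta)\le(\sqrt2/|y|)^n,\qquad V_n(\delta)\le (C/\sqrt n)^n,\qquad V_n(0)=n^{-n/2}e^{O(n)}.
\end{equation}
Taking $\lambda=0$, we see that a random $M\in\M_n(k)$ satisfies
\[
\Pr(\det M=0)\sim\frac{2n^2+V_n(0)\log k}{(2k+1)^n}
\]
as $n+k\to\infty$ in any manner. The two terms exchange dominance when $\log\log k\sim\frac12n\log n$. The elementary explanation of singularity therefore remains correct until the entries are more than doubly exponential in the dimension. For values of $\lambda$ at which both main terms are very small, \eqref{formula} is of course only an upper bound.

We can also sum over $\lambda$, after checking in Section~\ref{asymptotics} that few matrices are counted twice.

\begin{corollary}\label{any}
For all $n\ge3$ and $k\ge1$, with absolute constants,
\[
|\M_n^\Z(k)|=q^{n^2-n+1}\bigg(2n+\frac{2n(n-1)(2q^2+1)}{3q^2}+\log k\int_\R V_n(\delta)\,d\delta+O(e^{-cn})\bigg).
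\]
\end{corollary}

Both results rest on the following statement about eigenvectors.

\begin{theorem}\label{structure}
There is an absolute constant $c>0$ with the following property. For every $\ep>0$ there is an $h$ such that, for all integers $n\ge2$, $k\ge1$ and $\lambda$, the number of matrices in $\M_n^\lambda(k)$ having no left or right integer $\lambda$-eigenvector of length at most $h$ is
\[
\ll_\ep(\ep+q^{-c})^n\,q^{n^2-n}\log q.
\]
\end{theorem}

For random sign matrices, Arratia and DeSalvo \cite[Conjecture 2]{AD}, extending a suggestion in \cite{KKS}, conjectured that null vectors of bounded length account for singularity to every exponential order. Theorem~\ref{structure} proves the analogue, relative to the main term $q^{-n}$, whenever $k$ tends to infinity with $n$, however slowly, and $\log k\le e^{O(n)}$. It does not settle their conjecture, which concerns a fixed set of entries.

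Uniformity in both parameters also has an extremal consequence.

\begin{corollary}\label{mds}
For all $n\ge2$ and $k\ge1$ there are $\gg nk$ vectors in $\{-k,\dots,k\}^n$, any $n$ of which are linearly independent. The implied constant is absolute.
\end{corollary}

For comparison, Konyagin and Sudakov \cite{KS} proved the upper bound $O(nk\sqrt{\log k})$ for large $k$ and $n\ge\log k$.

We now describe what was known. For $n=2$, formula \eqref{formula} is \cite[Theorem 1]{MW}, with $V_2(\delta)=6V(2\delta)/\pi^2$ in the notation used there. For fixed $n$ and $\lambda=0$ it is Katznelson's theorem \cite{Kat}, and the order of magnitude of $|\M_n^\Z(k)|$ for fixed $n$ is also known (see \cite{Shp} and \cite[Theorem 2.1]{AO}). The implied constants in these results depend on $n$.

For a fixed distribution of entries, exponential bounds for singularity go back to Kahn, Koml\'os and Szemer\'edi \cite{KKS}. They were improved by Tao and Vu \cite{TV} and by Bourgain, Vu and Wood \cite{BVW}, who also bounded the probability of an integer eigenvalue in $\M_n(k)$ by $(q^{-1/2}+o(1))^n$. Tikhomirov \cite{Tik} found the correct exponential rate of singularity for signs, and Jain, Sah and Sawhney \cite{JSS} did so for all finitely supported distributions. Recently Hu, Song and Wu \cite{HSW} obtained the leading term for entries uniform on any fixed finite set. Their theorem contains the asymptotic $2n^2q^{-n}$ for fixed $k$ and $\lambda=0$. When $n$ and $k$ are both unrestricted, the best result we know of is the upper bound $k^{-cn}$ of Karingula and Lovett \cite{KL}. We use none of these theorems, and we have not compared our method with that of \cite{HSW}.

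The proof divides according to whether $q$ exceeds a fixed power of $n$. If it does, we sum over null vectors as in \cite{Kat}. The usual lattice point estimates lose factors like $n^{n^2}$, so we arrange that every large loss is paid for by a short vector in a dual lattice. If $q$ is smaller, we first show that a null vector which is not sparse is orthogonal to very few possible rows. Here we combine the Fourier method of Hal\'asz \cite{Hal} with a $2$-adic version of the threshold scale of \cite{Tik}, and with dissociated frequencies as in \cite{TV}. We then show that the shorter of the two null vectors is almost determined by $n-2$ rows or columns. That step needs information modulo all primes at once. For it we borrow from Nguyen and Wood \cite{NW} the use of a nonzero minor to limit the primes, and from \cite{FJLS,CMMM} the idea of describing a structured vector by a few of its coordinates.

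\section{Preliminaries about vectors and lattices}

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Let $M$ be uniform in $\M_n(k)$ and put $N=M-\lambda I$. If $|\lambda|>nq/2$, then $\M_n^\lambda(k)$ is empty and both main terms in \eqref{formula} vanish. So we assume that $|\lambda|\le nq/2$. Every row and column of $N$ then has length at most $nq$. Note that $N^T$ has the same distribution as $N$.

A \emph{circuit} of a matrix is a primitive integer null vector of minimal support. A vector is \emph{elementary} if it equals $\pm e_i$ or $\pm e_i\pm e_j$ with $i\ne j$.

Let $x$ be uniform in $\{-k,\dots,k\}^n$. For a vector $w$ with coordinates in an abelian group, put
\[
\rho(w)=\max_b\Pr(x\cdot w=b).
\]
Each row of $N$ annihilates $w$ with probability at most $\rho(w)$. Deleting coordinates of $w$, or applying a homomorphism to them, cannot decrease $\rho(w)$.

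Let $\phi(t)=|\sin(\pi qt)/(q\sin\pi t)|$ be the modulus of the characteristic function of an entry. For $w\in(\Z/m\Z)^n$, Fourier inversion gives
\begin{equation}\label{fourier}
\rho(w)\le\frac1m\sum_{t\bmod m}\prod_j\phi(tw_j/m).
\end{equation}
We write $\|t\|$ for the distance from $t$ to $\Z$.

\begin{lemma}\label{kernel}
Let $\psi(u)=e^{-u^2/2}$ for $0\le u\le1$ and $\psi(u)=1/(2u)$ for $u>1$. Then $\phi(t)\le\psi(q\|t\|)$, and for real $s\ge2$,
\begin{equation}\label{moment}
\frac1m\sum_{j\bmod m}\phi(j/m)^s\le\frac1m+\frac C{q\sqrt s}.
\end{equation}
If $s\ge2$ coordinates of $w\in(\Z/m\Z)^n$ have order at least $q\sqrt s$, then $\rho(w)\le C/(q\sqrt s)$.
\end{lemma}

\begin{proof}
For $|t|\le1/q$ we have $\phi(t)=\E\cos(2\pi x_1t)\le1-8t^2\,\E x_1^2\le1-q^2t^2/2$. Elsewhere we use $|\sin\pi t|\ge2\|t\|$. Since $\psi$ is decreasing and $\int_0^\infty\psi^s\ll s^{-1/2}$, we obtain \eqref{moment}. The last assertion follows from \eqref{fourier}, H\"older's inequality, and \eqref{moment} with $m$ replaced by the order of each coordinate.
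\end{proof}

\begin{lemma}\label{short}
Let $v\in\Z^n$ be primitive. If $v$ is not elementary, then $\rho(v)\le7/(9q)$. For every $\ep>0$ there is an $h=h(\ep)$ such that $|v|>h$ implies $\rho(v)\le(\ep+1/q)/q$.
\end{lemma}

\begin{proof}
If two nonzero coordinates have ratio $a/b$ in lowest terms, with $|a|\ge|b|$, then $\rho(v)\le\lceil q/|a|\rceil/q^2$. This is at most $2/(3q)$ when $|a|\ge2$. If there is no such pair and $v$ is not elementary, then
\[
\rho(v)\le\rho(1,1,1)=(3q^2+1)/(4q^3)\le7/(9q).
\]
The second bound holds if some ratio has $|a|\ge1/\ep$. By Lemma~\ref{kernel}, applied modulo a large prime, it also holds if $v$ has at least $C/\ep^2$ nonzero coordinates. The remaining primitive vectors have length bounded in terms of $\ep$.
\end{proof}

The next lemma shows that we never need to look at very long null vectors.

\begin{lemma}\label{height}
If $N$ is singular, then $N$ or $N^T$ has a circuit of length at most $H_0=n^{n/2}q^{(n-1)/2}$.
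\end{lemma}

\begin{proof}
Let $N$ have rank $r$; we may assume $r\ge1$. The array of $r\times r$ minors has rank one, so the minor with rows $R$ and columns $J$ equals $a_Rb_J$ for suitable integers $a_R,b_J$. By Hadamard's inequality, $\max|a_R|\max|b_J|\le(nq)^{n-1}$. After transposing if necessary, $\max|b_J|\le(nq)^{(n-1)/2}$. Choose $r$ independent columns and one further column. The null vectors supported on them form a line. By Cramer's rule this line is spanned by a vector whose nonzero coordinates are among the $\pm b_J$.
\end{proof}

If $d$ independent vectors belong to a lattice of rank $d$, then the parallelepiped they span contains a fundamental domain. We use this repeatedly, beginning with the following standard bound.

\begin{lemma}\label{points}
If the points of a lattice $\Lambda\subset\R^d$ in a symmetric convex body $K$ span $\R^d$, then there are at most $(d+1)^d\vol(K)/\det\Lambda$ of them.
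\end{lemma}

\begin{proof}
Some fundamental domain lies in $dK$. Its translates by these points are disjoint subsets of $(d+1)K$.
\end{proof}

For primitive $v\in\Z^n$, let $\Lambda_v=\Z^n\cap v^\perp$. This lattice has determinant $|v|$, and its dual $\Lambda_v^*$ is the orthogonal projection of $\Z^n$ onto $v^\perp$. Let $r(v,\eta)$ be the dimension of the span of the vectors in $\Lambda_v^*$ of length at most $\eta$. Banaszczyk's theorem \cite{Ban} states that the successive minima of a lattice of rank $d$ satisfy $\lambda_i(\Lambda)\lambda_{d+1-i}(\Lambda^*)\le d$. Therefore
\begin{equation}\label{transfer}
\Lambda_v\text{ contains }n-1-r(v,\eta)\text{ independent vectors of length at most }n/\eta.
\end{equation}

\begin{lemma}\label{skew}
Let $H\ge1$, $0<\eta\le1$ and $1\le r\le n-1$. The number of primitive $v$ with $|v|\le H$ and $r(v,\eta)\ge r$ is at most $H^n(n^{Cn}H\eta^{n-1})^r$.
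\end{lemma}

\begin{proof}
There are $z_1,\dots,z_r\in\Z^n$ and $t_1,\dots,t_r\in[0,1)$ such that $v,z_1,\dots,z_r$ are independent and $|z_i-t_iv|\le\eta$. Round each $t_i$ down to a multiple of $\eta/H$, which leaves at most $(2H/\eta)^r$ possibilities. The $n$ integer points $(v_j,z_{1j},\dots,z_{rj})$ span $\R^{r+1}$ and lie in the body
\[
\{(a,b_1,\dots,b_r):|a|\le H,\ |b_i-t_ia|\le2\eta\},
\]
whose volume is $2H(4\eta)^r$. By Lemma~\ref{points}, there are at most $n^{Cr}H\eta^r$ choices for each of them.
\end{proof}

\section{Enumeration of null vectors}\label{enumeration}

Call a primitive vector $v$ \emph{regular} if $r(v,q^{-3/4})=0$, and \emph{good} if $r(v,q^{-1/2})=0$. Good vectors are regular.

\begin{lemma}\label{rows}
Suppose that $q\ge n^{12}$. Let $v$ be primitive, and put $r=r(v,q^{-3/4})$.
\begin{enumerate}[(a)]
\item If $v$ is regular, or is a circuit of some possible value of $N$, then $\rho(v)\le Cn^{3r}/(q|v|)$.
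\item If $v$ is good and $\kappa=2n^2q^{-1/2}$, then $q^n\Pr(Nv=0)$ lies between the two numbers
\[
(1\pm\kappa)^{n(n-1)}\,G\Big(v,\frac{\lambda}{(1\pm\kappa)q}\Big).
\]
\item If $v$ is good and $1\le m\le q^{1/4}$, then each row of $N$ lies in a given coset of $m\Lambda_v$ in $\Lambda_v$ with probability at most $Cm^{1-n}/(q|v|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $b$, and let $K_L$ be the section of $[-L/2,L/2]^n$ by the hyperplane $x\cdot v=b$. Its volume is $|v|L^{n-1}g_v(b/L)\le\sqrt2L^{n-1}$. The integer points of this hyperplane form a translate of $\Lambda_v$, and we must count those in $K_q$.

If $v$ is good, then by \eqref{transfer} the lattice $\Lambda_v$ has a fundamental domain within distance $n^2\sqrt q=\kappa q/2$ of the origin. Its translates by the points being counted cover $K_{(1-\kappa)q}$ and pack into $K_{(1+\kappa)q}$. Taking $b=\lambda v_i$ for the $i$th row gives (b). The same packing argument gives (c), since $m\Lambda_v$ has a fundamental domain within distance $n^2q^{3/4}\le q/n$ of the origin.

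If $v$ is a circuit with support $U$, then $v^\perp$ is spanned by the rows of $N$ restricted to $U$, together with the $e_j$ for $j\notin U$. In both cases of (a), therefore, some fundamental domain of $\Lambda_v$ lies in a sum $P_1+P_2$ of parallelepipeds. Here $P_1$ is spanned by $n-1-r$ vectors of length at most $nq^{3/4}$, and $P_2$ by $r$ vectors of length at most $nq$. Now $P_2$ is covered by $n^{3r}$ translates of $n^{-3}P_2$, and $P_1+n^{-3}P_2$ lies within distance $2q/n$ of the origin. So the number of points is at most $n^{3r}\vol(K_{(1+4/n)q})/|v|\le Cn^{3r}q^{n-1}/|v|$.
\end{proof}

\begin{lemma}\label{large}
There is an absolute constant $C_0\ge12$ such that the following hold when $q\ge n^{C_0}$.
\begin{enumerate}[(a)]
\item The probability that $N$ has an irregular circuit of length at most $H_0$ is $O(q^{-11n/10})$.
\item For $H\ge1$, the sum of $\Pr(Nv=0)$ over regular $v$ with $H<|v|\le2H$ is at most $q^{-n}(C/H+C/\sqrt n)^n$.
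\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=2^{-j}H_0\ge1$ with $j\ge0$. By Lemmas~\ref{skew} and~\ref{rows}(a), the irregular circuits with $H/2<|v|\le H$ contribute at most
\[
\sum_{r\ge1}H^n\big(n^{Cn}Hq^{-3(n-1)/4}\big)^r\Big(\frac{Cn^{3r}}{qH}\Big)^n
\le q^{-n}\sum_{r\ge1}\big(n^{Cn}2^{-j}q^{-(n-1)/4}\big)^r.
\]
Since $(n-1)/4\ge n/8$, the ratio of the last series is at most $2^{-j-1}q^{-n/10}$ if $C_0$ is large. Summing over $j$ gives (a). Part (b) follows from Lemma~\ref{rows}(a), because a ball of radius $2H$ contains at most $C^n(1+H/\sqrt n)^n$ integer points.
\end{proof}

These estimates say nothing when $q<n^{C_0}$. That range is covered by the following proposition, whose proof occupies Sections~\ref{key section} and~\ref{gcd section}.

\begin{proposition}\label{key}
There is an absolute constant $\gamma>0$ with the following property. For every $\ep>0$ there is an $h$ such that, if $q<n^{C_0}$, then the probability that $N$ is singular while neither $N$ nor $N^T$ has a circuit of length at most $h$ is $\ll_\ep(\ep+q^{-\gamma})^nq^{-n}$.
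\end{proposition}

\begin{proof}[Proof of Theorem~\ref{structure} assuming Proposition~\ref{key}]
We may assume that $q\ge n^{C_0}$. There are $O(n\log q)$ dyadic ranges between $h$ and $H_0$. By Lemmas~\ref{height} and~\ref{large}, the probability in question is
\[
\ll q^{-11n/10}+q^{-n}(C/h+C/\sqrt n)^n\,n\log q.
\]
It suffices to take $h$ to be a large multiple of $1+1/\ep$.
\end{proof}

\section{The asymptotic formulas}\label{asymptotics}

Put $\I(\delta)=\int_{S^{n-1}}G(\omega,\delta)\,d\omega$. The function $G(y,\delta)$ is homogeneous of degree $-n$ in $y$. It may be discontinuous on the coordinate axes, so its Riemann sums need a little care.

\begin{lemma}\label{riemann}
If $|\delta|,|\delta'|\le n$, then $|\I(\delta)-\I(\delta')|\le n^{Cn}|\delta-\delta'|^{1/2}$. Moreover, for $1\le A\le A'$,
\[
\sum_{\substack{v\text{ primitive}\\A<|v|\le A'}}G(v,\delta)=\frac{\I(\delta)}{\zeta(n)}\log\frac{A'}A+O(n^{Cn}A^{-1/2}).
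\]
\end{lemma}

\begin{proof}
Let $y,y'$ have lengths in $[\frac12,3]$, and put $\kappa=|y-y'|+|\delta-\delta'|$. Relabel so that $y_1$ and $y_2$ are the two largest coordinates of $y$ in absolute value, in that order. If the $X_j$ are independent and uniform on $[-\frac12,\frac12]$, then
\[
g_y(t)=|y_1|^{-1}\Pr\Big(\Big|t-\sum_{j\ge2}X_jy_j\Big|\le|y_1|/2\Big),
\]
and the random sum has density at most $1/|y_2|$. When $\kappa\le|y_2|/2$, it follows that $|g_y(\delta y_i)-g_{y'}(\delta'y_i')|\le n^C\kappa/|y_2|$. Together with \eqref{size}, this gives in all cases
\[
|G(y,\delta)-G(y',\delta')|\le n^{Cn}\min\{1,\kappa/|y_2|\}\le n^{Cn}\kappa^{1/2}\sum_j|y_j|^{-1/2}.
\]
The last sum has integral at most $C^n$ over $1\le|y|\le2$. This proves the first assertion.

Now consider a shell $H<|y|\le H'$ with $n\le H\le H'\le2H$. Round each $y$ to the nearest integer point and rescale by $H$. The same inequality shows that the sum of $G$ over all integer points of the shell differs from the integral by $O(n^{Cn}H^{-1/2})$; the unit cubes meeting the boundary contribute only $O(n^{Cn}/H)$. Adding such shells, and estimating the range $|y|\le n$ trivially, we get
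\[
\sum_{A<|v|\le A'}G(v,\delta)=\I(\delta)\log(A'/A)+O(n^{Cn}A^{-1/2})
\]
for all $0<A\le A'$. Apply this to $A/d$ and $A'/d$, multiply by $\mu(d)d^{-n}$, and sum over $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The probability that $Ne_i=0$ is $q^{-n}\mathbf 1\{|\lambda|\le k\}$. For either sign, the probability that $N(e_i\pm e_j)=0$ is $q^{-n}\max\{0,1-|\lambda|/q\}^2$. Hence
\begin{equation}\label{elementary}
\sum_{v\text{ elementary}}\Pr(Nv=0)=q^{-n}E_n(\lambda/q).
\end{equation}
Such sums count both $v$ and $-v$, which has the same effect as counting left and right null vectors up to sign. Let $C_1$ be a large absolute constant.

{\em$\bullet$ Case 1: $\log q\le C_1n^5$.} By \eqref{size}, the term $V_n\log k$ is absorbed by the error. Apply Theorem~\ref{structure} with a fixed $\ep$ satisfying $\ep+3^{-c}<1$. There are $n^{O(1)}$ primitive vectors of length at most $h$, and by Lemma~\ref{short} those that are not elementary contribute $n^{O(1)}(7/9)^nq^{-n}$. This gives the upper bound.

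Any two of the $2n^2$ elementary left and right events impose at least $2n-1$ independent linear conditions on the entries. They therefore occur together with probability at most $q^{1-2n}$. Since $n^4q^{1-n}\ll e^{-cn}$, the Bonferroni inequality gives the lower bound.

{\em$\bullet$ Case 2: $\log q>C_1n^5$.} Here any quantity of the form $e^{O(n^4)}q^{-c}\log q$ is $O(e^{-n})$. Put $Y=\exp(n^4)$ and $H_1=q^{(n-1)/2}/Y$. Let $\G$ be the set of good vectors of length at most $H_1$, and put
\[
\Sigma=\sum_{v\in\G}\Pr(Nv=0).
\]
Lemma~\ref{skew} with $r=1$, summed over dyadic ranges, gives
\begin{equation}\label{not good}
\sum_{\substack{v\text{ primitive},\ v\notin\G\\|v|\le H_1}}|v|^{-n}\le n^{Cn}/Y.
\end{equation}
By Lemma~\ref{height}, if $N$ is singular then $N$ or $N^T$ has a circuit of length at most $H_0$. Lemma~\ref{large}(a) disposes of irregular circuits, and Lemma~\ref{large}(b) disposes of the $O(n^4)$ dyadic ranges above $H_1$. The remaining circuits outside $\G$ are handled by \eqref{not good} and Lemma~\ref{rows}(a). Thus $\Pr(\det N=0)\le\Sigma+O(e^{-n}q^{-n})$.

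For the reverse inequality we must control multiple counting. Let $v\in\G$ and $m\le q^{1/4}$, and consider a subset of $(\Lambda_v/m\Lambda_v)^n$ of density $\theta$. By Lemma~\ref{rows}(c), the probability that $Nv=0$ and the rows of $N$ reduce into this subset is at most
\begin{equation}\label{sieve}
\theta\,(C/(q|v|))^n.
\end{equation}
The sum of \eqref{sieve} over $\G$ is at most $\theta C^nq^{-n}\log q$. If $N$ has rank at most $n-2$, then its rows fail to span $\Lambda_v/p\Lambda_v$ for every prime $p$, and this condition has density at most $1/p$. Taking $p$ between $q^{1/4}/2$ and $q^{1/4}$, we see that such matrices contribute $O(e^{-n}q^{-n})$ to $\Sigma$.

Next let $u,v\in\G$. The integer matrices with right null vector $v$ and left null vector $u$ form the lattice $\Lambda_u\otimes\Lambda_v$, of rank $(n-1)^2$ and determinant $(|u||v|)^{n-1}$. By \eqref{transfer}, it has $(n-1)^2$ independent vectors of length at most $n^2q$. As a point of $\R^{n^2}$, the matrix $N$ also has length at most $n^2q$. Lemma~\ref{points} therefore gives
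\[
\sum_{u,v\in\G}\Pr(Nv=0,\ N^Tu=0)\le e^{Cn^3}q^{1-2n}\Big(\sum_{v\in\G}|v|^{1-n}\Big)^2\le e^{Cn^3}q^{1-2n}H_1^2\ll e^{-n}q^{-n}.
\]
So the probability that $N$ or $N^T$ has a null vector in $\G$ is $\Sigma+O(e^{-n}q^{-n})$, and so is $\Pr(\det N=0)$.

It remains to evaluate $\Sigma$. The elementary vectors belong to $\G$ and contribute \eqref{elementary}. The other vectors of length at most $Y$ contribute $O(e^{-cn}q^{-n})$: we use Lemma~\ref{short} up to a large constant length and Lemma~\ref{large}(b) beyond it. For the rest we apply Lemma~\ref{rows}(b), restore the missing primitive vectors by \eqref{not good} and \eqref{size}, and use both parts of Lemma~\ref{riemann}. Their contribution is
\[
q^{-n}\Big(\frac{\I(\lambda/q)}{\zeta(n)}\log\frac{H_1}Y+O(e^{-n})\Big).
\]
Since $\log(H_1/Y)=\frac{n-1}2\log k+O(n^4)$, the theorem follows from \eqref{size}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{any}]
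By the Brunn--Minkowski inequality, $V_n$ is even and nonincreasing on $[0,\infty)$. Hence $\sum_\lambda V_n(\lambda/q)=q\int V_n+O(V_n(0))$. Also $\sum_{|\lambda|<q}(1-|\lambda|/q)^2=(2q^2+1)/(3q)$. Summing \eqref{formula} over $|\lambda|\le nq/2$ now gives the upper bound.

For the lower bound in Case 1, apply the Bonferroni inequality to the $O(n^2q)$ elementary events with $|\lambda|<q$. Their pairwise intersections have total probability $O(n^4q^{3-2n})$, which is $O(e^{-cn}q^{1-n})$.

In Case 2, it suffices to bound the probability that $Nv=0$ for some $v\in\G$ and $M$ has an integer eigenvalue other than $\lambda$. In that event, the map induced by $N$ on $\F_p^n/\langle v\rangle$ has an eigenvalue in $\F_p$ for every prime $p$. For uniformly distributed rows in $\Lambda_v/p\Lambda_v$, this map is a uniform matrix of size $d=n-1\ge2$. There are at least $p^d/(2d)$ monic irreducible polynomials of degree $d$, and each is the characteristic polynomial of $|\mathrm{GL}_d(\F_p)|/(p^d-1)\ge p^{d^2-d}/4$ matrices. So the condition at $p$ has density at most $1-1/(8n)$.

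Let $m$ be the largest product of initial primes that does not exceed $q^{1/4}$. It has $\gg\log q/\log\log q$ prime factors. Since $n\le(\log q)^{1/5}$, the bound \eqref{sieve} applies with $\theta\ll\exp(-(\log q)^{3/4})$. Its sum over $v$ and $\lambda$ is $O(e^{-n}q^{1-n})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mds}]
Theorem~\ref{main} implies that $\Pr(\det M=0)\le Cn^2q^{1-n}$. Among $d=\lfloor cnq\rfloor$ random vectors, the expected number of dependent $n$-subsets is thus at most $Cn^2q^{1-n}d^n/n!$. This is at most $d/2$ if $c$ is small. Choose an outcome with at most $d/2$ such subsets and delete one vector from each. If fewer than $n$ vectors remain, use the standard basis instead.
\end{proof}

\section{Proving the key proposition}\label{key section}

From now on $q<n^{C_0}$. We may assume that $n$ is large, since otherwise $q$ is bounded as well. All $o(\cdot)$ estimates are uniform in $q$ and $\lambda$. Put $s=\lceil n^{1/3}\rceil$.

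Let $\beta=\int_0^1\phi$. Since $\int_0^1\phi^2=1/q$ and $\phi$ is not constant, we have $1/q\le\beta<q^{-1/2}$. The bound $\phi(t)\le\min\{1,1/(2q\|t\|)\}$ gives $\beta\le(1+\log q)/q$. We may therefore fix an absolute $\gamma$ with $0<\gamma\le1/(100C_0)$ such that $\beta\le q^{-1/2-2\gamma}$ for every odd $q\ge3$. The number $\tau=q^\gamma\beta$ then satisfies
\begin{equation}\label{tau}
\tau^2\le q^{-1-2\gamma},\qquad q\tau\le n^{1/50}.
\end{equation}
Thus two rows, each costing $\tau^n$, will together cost less than $q^{-n}$.

\begin{lemma}\label{two-adic}
With probability $1-O(q^{-n}n^{-n/10})$, every circuit $v$ of $N$ with more than $s$ nonzero coordinates satisfies $\rho(v)\le4\tau^n$.
\end{lemma}

\begin{proof}
Order the coordinates of such a circuit by increasing $2$-adic valuation. Let $U$ index the first $s$ of them, and let $a_1$ be the valuation of the next. The columns in $U$ are independent over $\Q$. They satisfy the relation $v_U$ modulo $2^{a_1}$, and $v_U$ has an odd coordinate. So $2^{a_1}$ divides a nonzero $s\times s$ minor, and $a_1=O(s\log n)$. Put $a_2=a_1+\lceil\log_2(qn)\rceil$.

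For $a_1\le a\le a_2$, call a vector modulo $2^a$ \emph{thin} if at most $n/\log^2n$ of its coordinates are nonzero and at most $s$ are not divisible by $2^{a_1}$. The number of thin vectors is at most
\[
e^{o(n)}\,2^{a_2s}(2qn)^{n/\log^2n}=e^{o(n)},
\]
even after summing over $a_1$ and $a$.

If $v\bmod2^{a_2}$ is thin, note that its coordinates in $U$ have order at least $qn$. By Lemma~\ref{kernel}, the probability that $N$ annihilates some such vector is at most $e^{o(n)}(C/(qn^{1/6}))^n$, which is acceptable.

Otherwise, since $a_2-a_1=O(\log n)$, some valuation in $[a_1,a_2)$ occurs at least $n/\log^4n$ times. Let $a$ be the least one. Then $v\bmod2^a$ is thin. Put $J=\{j:2^a\mid v_j\}$ and $y=2^{-a}v_J$. We have $|J|\ge n-n/\log^2n$, and $y$ has at least $n/\log^4n$ odd coordinates. For $m=2,4,8,\dots$ define
\[
\sigma_m=\sum_{\substack{t\bmod m\\t\text{ odd}}}\ \prod_{j\in J}\phi(ty_j/m).
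\]
By \eqref{fourier}, $\rho(y\bmod m)\le(1+\sigma_2+\sigma_4+\dots+\sigma_m)/m$. There are $O(n\log n)$ powers of $2$ up to $\tau^{-n}$. If $\sigma_m\le n^{-2}$ for all of them, then $\rho(v)\le4\tau^n$, as desired.

If not, let $m\le\tau^{-n}$ be the least power of $2$ with $\sigma_m>n^{-2}$. The vector $w=v\bmod2^am$ satisfies $Nw=0$ and
\[
\rho(w)\le\rho(y\bmod m/2)\le4/m.
\]
We take a union bound over such $w$. There are $e^{o(n)}$ choices for $a_1$, $a$, $m$ and $w\bmod2^a$, and these determine $J$. There are then $m^{n-|J|}$ choices for the coordinates outside $J$. If $y\bmod m$ is confined to a set of density $\theta$, the total probability is at most $e^{o(n)}4^n\theta$. So it suffices to obtain $\theta\le(C/(qn^{1/5}))^n$ in each of two cases.

{\em$\bullet$ Case 1: some term of $\sigma_m$ exceeds $e^{-\sqrt n}$.} Multiplying $w$ by an odd number preserves all of the properties above, so we may assume that $\prod_J\phi(y_j/m)>e^{-\sqrt n}$. The odd coordinates give $\psi(q/m)^{n/\log^4n}>e^{-\sqrt n}$, which forces $m\ge qn^{1/5}$. Markov's inequality and \eqref{moment}, with exponent $\sqrt n$, now give
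\[
\theta\le e^n\Big(\frac1m+\frac C{qn^{1/4}}\Big)^{|J|}\le\Big(\frac C{qn^{1/5}}\Big)^n.
\]
Here we used $(qn)^{n-|J|}=e^{o(n)}$.

{\em$\bullet$ Case 2: every term of $\sigma_m$ is at most $e^{-\sqrt n}$.} Put $D=(qn)^3$ and $\ell=\lceil\log^2n\rceil$. Call a tuple of residues modulo $m$ \emph{dissociated} if it satisfies no nontrivial linear relation with integer coefficients in $[-D,D]$. A dissociated tuple of length less than $\ell$ remains so after adjoining any residue, with at most $D(2D+1)^\ell=e^{O(\log^3n)}$ exceptions. The exceptions contribute at most $1/(2n^2)$ to $\sigma_m$. Hence
\begin{equation}\label{tuples}
\sum_{(t_1,\dots,t_\ell)\text{ dissociated}}\ \prod_{j\in J}\prod_{i=1}^\ell\phi(t_iy_j/m)\ge(2n^2)^{-\ell}.
\end{equation}
The function $\phi$ is $O(q)$-Lipschitz, so its Fej\'er mean of degree $D$ is uniformly within $O(qD^{-1}\log D)$ of it. Thus $\phi$ is majorized by a trigonometric polynomial of degree $D$ with constant term at most $\beta(1+1/n)$. Expanding this polynomial shows that, for a dissociated tuple and uniform $y_j$, the mean of $\prod_i\phi(t_iy_j/m)$ is at most $\beta^\ell(1+1/n)^\ell$. Markov's inequality, applied to \eqref{tuples}, gives
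\[
\theta\le\big(2en^2m\beta^{|J|}\big)^\ell\le\big(2en^2q^{-\gamma n+n/\log^2n}\big)^\ell\le e^{-cn\log^2n}.
\]
This is smaller than required.
\end{proof}

We need one more fact about null vectors, which we prove in the next section. Call $v\in\Z^n$ \emph{nearly coprime} if for each $i$ with $v_i\ne0$ there is a $j\ne i$ such that $\gcd(v_i,v_j)\le\exp(n^{0.96})$.

\begin{lemma}\label{gcd}
Let $B$ be obtained from $N$ by deleting a specified row. The probability that $B$ has rank $n-1$, and that its circuit has more than $s$ nonzero coordinates but is not nearly coprime, is $O(n^{-n/25})$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{key} assuming Lemma~\ref{gcd}]
Take $h=h(\ep/2)$ from Lemma~\ref{short}. A circuit with at most $s$ nonzero coordinates has entries bounded by $(nq)^s$, so there are only $e^{o(n)}$ possibilities for it. Those longer than $h$ contribute at most
\[
e^{o(n)}(\ep/2+1/q)^nq^{-n}\ll(\ep+q^{-\gamma})^nq^{-n}.
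\]
By Lemma~\ref{two-adic}, we may now assume that every circuit of $N$ or $N^T$ has more than $s$ nonzero coordinates and satisfies $\rho\le4\tau^n$.

{\em$\bullet$ Case 1: $N$ has rank at most $n-2$.} Some two rows lie in the span of the others. Expose the other $n-2$ rows and select one of their circuits by a fixed rule. It is a circuit of $N$, and the two remaining rows must annihilate it. This case has probability $O(n^2\tau^{2n})$.

{\em$\bullet$ Case 2: $N$ has rank $n-1$.} Let $v$ and $u$ be circuits of $N$ and $N^T$. Some $n-1$ rows determine $\pm v$, and the last row must annihilate it. By Lemma~\ref{gcd} and \eqref{tau}, the probability that $v$ is not nearly coprime is therefore
\[
\ll n\cdot n^{-n/25}\tau^n\le n\cdot n^{-n/50}q^{-n}.
\]
The same holds for $u$. By symmetry, it remains to treat the event that $u$ is nearly coprime and $|v|\le|u|$.

Choose $i$ with $|u_i|\ge|u|/\sqrt n$, and $j\ne i$ with $g=\gcd(u_i,u_j)\le\exp(n^{0.96})$. Let $A$ be $N$ with rows $i$ and $j$ deleted; it has rank $n-2$. Its integer null vectors form a lattice $K$ of rank $2$. If $d_A$ is the gcd of the maximal minors of $A$, then the standard formula for an orthogonal lattice gives $\det K=\sqrt{\det AA^T}/d_A$.

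The adjugate of $N$ is $d\,vu^T$ for a nonzero integer $d$. The maximal minors of $N$ with row $i$ deleted are thus $\pm du_iv_1,\dots,\pm du_iv_n$. Since row $j$ has length at most $nq$, it follows that
\[
|du_i||v|\le nq\sqrt{\det AA^T}.
\]
Expanding these minors along row $j$ shows that $d_A\mid du_i$. In the same way $d_A\mid du_j$, and so $d_A\le|d|g$. Therefore
\[
\det K\ge\frac{|u_i||v|}{nqg}\ge\frac{|v|^2}{n^{3/2}q\exp(n^{0.96})}.
\]
Hence $v$ is a primitive vector of $K$ in a disk, centered at the origin, of area $e^{o(n)}\det K$. By Lemma~\ref{points} there are only $e^{o(n)}$ such vectors, and they are determined by $A$. Rows $i$ and $j$ must both annihilate one of them that satisfies $\rho\le4\tau^n$. After summing over $i$ and $j$, the probability is $e^{o(n)}\tau^{2n}$.

By \eqref{tau} we have $e^{o(n)}\tau^{2n}\ll q^{-n-\gamma n}$, so both cases are acceptable.
\end{proof}

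\section{Common divisors of the coordinates}\label{gcd section}

Let $B$ be as in Lemma~\ref{gcd}. We first study its null vectors modulo all integers simultaneously.

\begin{lemma}\label{cyclic}
The following holds with probability $1-O(n^{-n/25})$. If every $s$ columns of $B$ are independent over $\Q$, then for every $m$, and every $w\in(\Z/m\Z)^n$ with $Bw=0$ whose coordinates generate $\Z/m\Z$,
\[
\rho(w)\le\max\big\{\exp(-n^{0.21}),\ \exp(n^{0.11})/m\big\}.
\]
\end{lemma}

\begin{proof}
Let $J$ be a set of at most $s$ indices. The \emph{type} of $w_J$ is the set of $a\in\Z^J$ with $a\cdot w_J=0$ and $\max|a_j|\le(nq)^3$. A type is determined by the subgroup of $\Z^J$ that it generates. This subgroup is generated by $O(s\log n)$ members of the type: a maximal independent subset generates a subgroup of index $n^{O(s)}$ in it, and each further generator at least halves the index. So the number of pairs consisting of $J$ and a type, over all moduli together, is $\exp(O(s^2\log^2n))=e^{o(n)}$.

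If $w$ is supported on $J$, then its type determines both $\rho(w)$ and the event $Bw=0$. A union bound gives the following, with probability $1-O(n^{-n/2})$.
\begin{enumerate}[(i)]
\item If $Bw=0$ and $w$ has at most $s$ nonzero coordinates, then $\rho(w)>1/n$.
\end{enumerate}
We claim that the following also holds, with probability $1-O(n^{-n/25})$.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item If $Bw=0$ and $\rho=\rho(w)\ge\exp(-n^{0.21})$, then all but at most $4n^{0.1}\log(1/\rho)$ coordinates of $w$ lie in a subgroup of order at most $2/\rho$.
\end{enumerate}

Put $\eta=n^{-0.1}$, and let $f_J$ be the probability mass function of $x_J\cdot w_J$. For every $J$ we have $\rho^2\le\|f_J\|_2^2\le1$. Starting from the empty set, build a set $J_1$ by adjoining indices for as long as some index multiplies $\|f_{J_1}\|_2^2$ by less than $1-\eta$. Build $J_2$ in the same way from the indices outside $J_1$. Then $J=J_1\cup J_2$ has size at most $4\eta^{-1}\log(1/\rho)\le s$. Since
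\[
\rho\le\|f_{J_1}*f_{J_2}\|_\infty\le\|f_{J_1}\|_2\|f_{J_2}\|_2,
\]
one of the two functions, which we call $f$, satisfies $\|f\|_2^2\ge\rho$.

The function $\Delta(b)=\|f-f(\cdot-b)\|_2/\|f\|_2$ is even and subadditive. For $j\notin J$, the stopping rule says that $\E\,\Delta((\xi-\xi')w_j)^2\le2\eta$, where $\xi,\xi'$ are independent and uniform on $\{-k,\dots,k\}$. Average the inequality
\[
\Delta(w_j)\le\Delta((\xi-\xi')w_j)+\Delta((\xi+1-\xi')w_j)
\]
over $\xi<k$ and all $\xi'$. We find that $w_j$ belongs to $\B=\{b:\Delta(b)\le5\sqrt\eta\}$.

Let $t=\lfloor1/(5\sqrt\eta)\rfloor$. Every $b$ in the $t$-fold sumset $t\B$ has $\Delta(b)\le1$, that is, $\langle f,f(\cdot-b)\rangle\ge\|f\|_2^2/2$. These inner products sum to $1$ over all $b$, so $|t\B|\le2/\rho$. If $t\B$ is the subgroup generated by $\B$, then $w$ satisfies (ii). If not, the Cayley graph generated by $\B$ has a geodesic of length $t$ starting at $0$. Translating $\B$ by every third vertex of this geodesic gives $|t\B|\ge t|\B|/3$, and so
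\begin{equation}\label{few}
\rho\le Cn^{-1/20}/|\B|.
\end{equation}

We take a union bound over vectors satisfying \eqref{few}. Fix $J_1$, $J_2$, the choice of $f$, and the type of $w_J$; there are $e^{o(n)}$ possibilities. Each element of $\B$ is a difference of two points in the support of $f$, and so equals $a\cdot w_J$ with $\max|a_j|\le q$. The type determines which such $a$ represent elements of $\B$, and which represent the same element. Fix one representative for each element. There are then at most $|\B|^n$ ways to express the coordinates outside $J$ in terms of $w_J$.

These data determine all relations on $w$ with coefficients at most $nq$ in absolute value. They therefore determine $\rho$ and the event $Bw=0$, whose probability is at most $\rho^{n-1}$. By \eqref{few} and the bound $|\B|\le2/\rho=e^{o(n)}$, the total probability is at most $C^nn^{-n/20}$. This proves (ii).

Now let $w$ be as in the statement, with $\rho(w)\ge\exp(-n^{0.21})$. Divide by the subgroup given by (ii). The image of $w$ has at most $s$ nonzero coordinates, so by (i) it satisfies $\rho>1/n$. Apply (ii) to this image and divide again. We obtain a null vector modulo some $m'\ge m\rho(w)/(4n)$. It has at most $4n^{0.1}\log n$ nonzero coordinates, and these generate $\Z/m'\Z$. The corresponding columns are independent over $\Q$, so $m'$ divides a nonzero minor formed from them. Hence $\log m'=O(n^{0.1}\log^2n)$, and $m\rho(w)\le\exp(n^{0.11})$.
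\end{proof}

\begin{proof}[Proof of Lemma~\ref{gcd}]
Let $v$ be the circuit. Since it has more than $s$ nonzero coordinates, every $s$ columns of $B$ are independent, and we may assume the conclusion of Lemma~\ref{cyclic}. Let $i$ be an index with $v_i\ne0$ at which near coprimality fails. Put $z=n^{0.95}$. Call a prime power \emph{heavy} if it divides $v_i$ and divides at least $z$ coordinates of $v$. If $Q$ is the least common multiple of the heavy prime powers, then
\[
\sum_j\log\gcd(v_i,v_j)\le n\log Q+z\log|v_i|.
\]
The left side exceeds $(n-1)n^{0.96}$, while $\log|v_i|=O(n\log n)$. Hence $Q>\exp(n^{0.2})$, and one of the following cases occurs.

{\em$\bullet$ Case 1: $Q$ has a divisor $m$ with $n^{0.2}<\log m\le2n^{0.2}$.} The vector $w=v\bmod m$ satisfies $\rho(w)\le\exp(n^{0.11})/m$ and $\prod_j\gcd(w_j,m)\ge m^z$. For a uniform residue $b$ we have
\[
\E\gcd(b,m)^{1/2}\le\prod_{p\mid m}(1-p^{-1/2})^{-1}\le\exp\big(C\sqrt{\log m}\big).
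\]
By Markov's inequality there are at most $m^{n-z/2}\exp(Cn^{1.1})$ such vectors $w$. Each is annihilated by $B$ with probability at most $\rho(w)^{n-1}$. Summing over $w$ and $m$ gives a probability of at most $\exp(-\frac12n^{1.15}+O(n^{1.11}))$.

{\em$\bullet$ Case 2: $Q$ has a prime divisor $p>\exp(n^{0.2})$.} Consider the columns $j$ with $p\nmid v_j$. They are dependent modulo $p$. They are independent over $\Q$, because column $i$ is not among them. Choose a minimal subset $U$ of them that is dependent modulo $p$, and let $w$ be the corresponding null vector modulo $p$. Then $|U|\le n-z$, and Lemma~\ref{cyclic} gives $\rho(w)\le\exp(-n^{0.19})$.

Choose $|U|-1$ rows whose restrictions to $U$ are independent modulo $p$. Extend them to a set $R$ of $|U|$ rows with $\det B_{R,U}\ne0$. Once $U$, $R$ and the rows in $R$ are given, $p$ is one of at most $n^2$ prime factors of this determinant, and each choice of $p$ determines $w$ up to a scalar. At least $z-1$ further rows must annihilate $w$. So this case has probability at most $4^nn^2\exp(-(z-1)n^{0.19})$.

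Both probabilities are $O(n^{-n/25})$. This proves the lemma, and with it Proposition~\ref{key}.
\end{proof}

\end{document}
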